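# From hyperlinearity to strong convergence: MF reduced C\*-algebras of lattices, braid groups and cubulated groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lifting theorem that turns Hilbert–Schmidt matrix approximations into operator-norm approximations, for a class of C\*-algebras that need not be nuclear or exact. It follows that $C_r^*(G)$ is MF for all real and complex hyperbolic lattices, for higher-rank lattices such as $SL_2(\mathbb Z[1/p])$, for all braid groups, for all amalgamated products and HNN extensions of amenable groups, and for all hyperlinear groups acting properly on CAT(0) cube complexes. The proof uses no random matrices, even for free groups.

## 1. Introduction

Fix a free ultrafilter $\omega$ on $\mathbb N$. Given integers $d_n\to\infty$, let $B=\prod_\omega M_{d_n}$ be the operator-norm ultraproduct, with its limit trace $\operatorname{tr}$. Put
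$$J=\{b\in B:\operatorname{tr}(b^*b)=0\},\qquad M=B/J .$$
Then $M$ is a II$_1$ factor. A tracial state on a separable unital C\*-algebra $A$ is *hyperlinear* if, for some $(d_n)$, it equals $\operatorname{tr}\circ e$ for a unital \*-homomorphism $e:A\to M$. It is *MF* if the same holds with $B$ in place of $M$.

A countable group $G$ is hyperlinear exactly when the canonical trace of $C_r^*(G)$ is hyperlinear. Sofic groups, and in particular residually finite groups, are hyperlinear. Following [GKMP], we call $G$ *MF* if this trace is MF. Equivalently, there are maps $\rho_n:G\to U(d_n)$ such that
$$\|\rho_n(g)\rho_n(h)-\rho_n(gh)\|\to0,\qquad \operatorname{tr}\rho_n(g)\to\delta_{g,1},\qquad \Big\|\sum c_g\rho_n(g)\Big\|\to\Big\|\sum c_g\lambda(g)\Big\|$$
for all $g,h\in G$ and all $\sum c_gg\in\mathbb C[G]$. Here $\lambda$ is the regular representation.

### Previous results

The problem of deciding which groups are MF is surveyed in [Ma] and [GKMP]. The main known cases are:

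- free groups (Haagerup–Thorbjørnsen [HT]);
- amenable groups (Tikuisis–White–Winter [TWW]);
- amenable-by-free groups (Rainone–Schafhauser [RSc]);
- amalgams of amenable groups over a *normal* subgroup (Schafhauser [S2]);
- limit groups (Louder–Magee [LM]);
- groups that virtually embed in right-angled Artin groups (Magee–Thomas [MT]).

In 2026, Gao, Kunnawalkam Elayavalli, Manzoor and Patchell [GKMP] added doubles of MF groups over separable subgroups, and graph products of exact residually finite MF groups. Gao, Kunnawalkam Elayavalli and Mj [GKM] added certain semidirect products, wreath products and free-by-cyclic groups.

For general C\*-algebras, Shulman [Sh] proved that hyperlinear traces are MF under homotopy-domination hypotheses. Groups that are not MF are now known to exist; see [FSS, Appendix A].

### New results

**Theorem A.** *The following countable groups are MF.*

1. *Every discrete subgroup of a finite product of groups $SO(n,1)$, $SU(n,1)$ and $SL_2(k)$, with $k$ a local field.*
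2. *Every hyperlinear group that acts metrically properly on a CAT(0) cube complex, of finite or infinite dimension.*
3. *Every fundamental group of a finite graph of amenable groups.*
4. *Every group with a finite-index subgroup $H$ that has a series $1=N_0\le\dots\le N_m=H$ of normal subgroups of $H$ with finitely generated free quotients $N_i/N_{i-1}$.*

To my knowledge, all four statements are new.

Part 1 covers all real and complex hyperbolic lattices. It also covers irreducible higher-rank lattices such as $SL_2(\mathbb Z[1/p])$ and $SL_2(\mathbb Z[\sqrt2])$.

Part 2 replaces virtual specialness by hyperlinearity, which is a necessary condition. Thompson's groups $F,T,V$ act properly on CAT(0) cube complexes [Fa], and they are sofic by the recent preprint [CJM]. Granting that preprint, they are MF.

Part 3 removes the normality hypothesis from [S2] and includes all Baumslag–Solitar groups. Hayes [Ha] asked whether MF groups are closed under amalgamation over amenable subgroups; this settles the case of amenable factors.

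Part 4 includes all braid groups and all extensions of one finitely generated free group by another.

By the standard argument recalled in [GKMP, §1.1], $\operatorname{Ext}(C_r^*(G))$ is not a group for any nonamenable $G$ in Theorem A.

For a free group, we can choose unitary representatives of the generators and obtain strongly convergent genuine representations. Magee [Ma, §2.2] notes that all known proofs of their existence rely on random matrix theory. The proof below does not.

Theorem A comes from a general criterion. For representations $\pi,\pi'$ of a group or an algebra, write $\pi\prec_{S,\eta}\pi'$ if there is an isometry $V$ with
$$\|V\pi(s)-\pi'(s)V\|\le\eta\qquad(s\in S).$$
All Hilbert spaces are separable, and $\pi^\infty$ denotes the countably infinite multiple of $\pi$.

**Definition.** A countable group $G$ is *chain amenable* if for every finite $S\subset G$ and $\eta>0$ there is a finite chain of unitary representations
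$$1_G=\pi_0\prec_{S,\eta}\pi_1\prec_{S,\eta}\dots\prec_{S,\eta}\pi_m=\lambda^\infty .$$
The length $m$ may depend on $(S,\eta)$. Amenability is the case in which one can always take $m=1$.

**Theorem B.** *Let $G$ be chain amenable, and suppose $C_r^*(G)$ satisfies the universal coefficient theorem (UCT). Then $G$ is MF if and only if it is hyperlinear.*

There is a C\*-algebraic version. Let $D$ be a unital C\*-algebra. A *representation of $A$ over $D$* is a possibly nonunital \*-homomorphism $A\to\mathcal L(\mathcal E)$, where $\mathcal E$ is a countably generated Hilbert $D$-module. Isometries between modules are required to be adjointable. If $\pi$ is a representation on a Hilbert space $H$, write $\pi_D=\pi\otimes1$ for the corresponding representation on $H_D=H\otimes D$.

**Definition.** A separable unital C\*-algebra $A$ is *chain nuclear* if for every finite $S\subset A$ and $\eta>0$ there is a finite chain of representations over $A$
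$$\mathrm{id}_A=\rho_0\prec_{S,\eta}\rho_1\prec_{S,\eta}\dots\prec_{S,\eta}\rho_m=\pi_A .$$
Here $\mathrm{id}_A$ is left multiplication on the module $A$, and $\pi$ is some Hilbert space representation.

**Theorem C.** *Let $A$ be chain nuclear and satisfy the UCT. Then every injective \*-homomorphism $e:A\to M$ with $e(1)\ne1$ lifts to a \*-homomorphism $A\to B$. Consequently, every faithful hyperlinear trace on $A$ is MF.*

### Method and credit

The strategy comes from Weinberger, Wu and Yu [WWY]. To classify quasi-representations, they pass to infinite-dimensional Fredholm quasi-representations, where Kasparov theory applies. They use tensor products and Fell absorption to replace approximate actions by genuine ones. They then return to matrices by absorption into a fixed representation.

Their objects are already almost multiplicative in operator norm. We apply the same scheme modulo $J$, in order to create operator-norm approximations. Their return to matrices uses quasidiagonality, which fails for $C_r^*(G)$ when $G$ is nonamenable. Lemma 3 replaces it.

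Three other ideas are borrowed. Lifting along $B\to M$ by KK-theory is Schafhauser's approach to the nuclear case [S1]. Lemma 1 is a fixed-tolerance form of Shulman's homotopy lifting theorem [Sh]; see also [CS]. Thomsen [Th] used deformations of representations to prove that extensions of $C_r^*(F_n)$ are semi-invertible.

## 2. Quoted results

We use Kasparov's stabilization theorem and quasicentral approximate units freely. We also use the noncommutative Tietze theorem, which says that $\mathcal L(H_B)\to\mathcal L(H_M)$ is surjective. The other operator-algebraic inputs are the following.

**(V)** (Voiculescu; see [BO, §1.7].) Let $\sigma$ and $\pi$ be unital Hilbert space representations of a separable unital C\*-algebra, with $\sigma$ faithful and of infinite multiplicity. Then $\sigma\oplus\pi$ is approximately unitarily equivalent to $\sigma$. In particular, $\pi\prec_{S,\eta}\sigma$ for all finite $S$ and all $\eta>0$.

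**(DE)** (Dadarlat–Eilers [DE, 3.6].) Let $A$ be separable, $D$ unital and $H$ infinite-dimensional. A *Cuntz pair* is a pair of representations $\phi,\psi:A\to\mathcal L(H_D)$ with $\phi(a)-\psi(a)$ compact for all $a$. Every class in $KK(A,D)$ is represented by such a pair. If $[\phi,\psi]=0$, there are a representation $\theta$ on $H_D$ and unitaries $u_n\in1+\mathcal K(H_D\oplus H_D)$ with
$$u_n(\phi\oplus\theta)(a)u_n^*\to(\psi\oplus\theta)(a)\quad\text{in norm, for all }a\in A .$$

**(UCT)** ([RS]; [Bl, §23].) If a separable $A$ satisfies the UCT, then for every $\sigma$-unital $D$ there is a natural exact sequence
$$0\to\operatorname{Ext}(K_*(A),K_{*+1}(D))\to KK(A,D)\to\operatorname{Hom}(K_*(A),K_*(D))\to0 .$$

**(Tu)** (Tu [Tu], building on Higson–Kasparov.) If $G$ has the Haagerup property, then $C_r^*(G)$ satisfies the UCT.

**(Pi)** (Pimsner [Pi]; see also [FG].) Let $G$ be the fundamental group of a finite graph of countable groups. If the reduced algebras of the vertex and edge groups satisfy the UCT, then so does $C_r^*(G)$.

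Statement (Pi) follows from Pimsner's six-term sequence in the first variable of $KK$. Indeed, $A$ satisfies the UCT if and only if $KK_*(A,D)=0$ for every separable $D$ with $K_*(D)=0$ [Bl, 23.10.5].

## 3. Four lemmas

Throughout Sections 3 and 4, $A$ and $e$ are as in Theorem C. A bar denotes reduction from $B$ to $M$.

Put $A_1=e(A)+\mathbb C1\subset M$ and $H=L^2(A_1,\operatorname{tr})\otimes\ell^2$. Let $\sigma_1$ be the representation of $A_1$ on $H$ by left multiplication, and put $\sigma=\sigma_1\circ e$. Since $e$ is injective and $e(1)\neq1$, the algebra $A_1$ is $A$ with a new unit adjoined. The representation $\sigma_1$ is faithful. Applying (V) to $A_1$ gives
$$\pi\prec_{S,\eta}\sigma\quad\text{for every Hilbert space representation $\pi$ of $A$, unital or not,}\tag{1}$$
for all finite $S\subset A$ and all $\eta>0$.

### Approximate representations

For a C\*-algebra $D$, let $T(D)$ be the convex set of sequences $\mathbf b=(b_k)_{k\ge1}$ of self-adjoint contractions in $D$. We call these *tuples*. Give $T(D)$ the metric
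$$\operatorname{dist}(\mathbf b,\mathbf c)=\sup_k2^{-k}\|b_k-c_k\| .$$
Fix a tuple $(a_k)$ that generates $A$. We identify a \*-homomorphism $\rho:A\to D$ with the tuple $(\rho(a_k))$.

Let $\mathcal F$ be the universal nonunital C\*-algebra generated by a sequence of self-adjoint contractions. Each tuple $\mathbf b$ defines a \*-homomorphism $f\mapsto f(\mathbf b)$ on $\mathcal F$. Fix a strictly positive element $h$ of the kernel of $\mathcal F\to A$, and define the *defect*
$$\operatorname{def}(\mathbf b)=\|h(\mathbf b)\| .$$

A tuple has defect zero exactly when it is a \*-homomorphism on $A$. Applying a \*-homomorphism does not increase the defect, and the defect of a direct sum is the maximum of the defects. Approximating $h$ by polynomials shows that the defect is uniformly continuous, with a modulus independent of $D$.

Put $T_\varepsilon(D)=\{\mathbf b\in T(D):\operatorname{def}(\mathbf b)<\varepsilon\}$. Write $\mathbf b\sim_\varepsilon\mathbf c$ if $\mathbf b$ and $\mathbf c$ are joined by a path in $T_\varepsilon(D)$. This set is open in $T(D)$, and metric balls are convex. Hence its path components are open, and paths may be taken piecewise linear.

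**Lemma 1 (path lifting).** *Let $\kappa:D\to D'$ be a surjection of unital C\*-algebras. Suppose $\mathbf c\in T_\varepsilon(D)$ and $\kappa(\mathbf c)\sim_\varepsilon\mathbf b$. Then there is $\mathbf c'\sim_\varepsilon\mathbf c$ with $\kappa(\mathbf c')=\mathbf b$.*

*Proof.* By induction on the number of segments, we may assume that the segment from $\kappa(\mathbf c)$ to $\mathbf b$ lies in $T_\varepsilon(D')$. Choose any lift $\mathbf y\in T(D)$ of $\mathbf b$, and a quasicentral approximate unit $(u_\alpha)$ of $I=\ker\kappa$. For $s\in[0,1]$ put
$$v_{\alpha,s}=s(1-u_\alpha),\qquad \mathbf c_{\alpha,s}=(1-v_{\alpha,s})^{1/2}\,\mathbf c\,(1-v_{\alpha,s})^{1/2}+v_{\alpha,s}^{1/2}\,\mathbf y\,v_{\alpha,s}^{1/2}.$$
For each $\alpha$ this is a path in $T(D)$ from $\mathbf c$ to a lift of $\mathbf b$. We claim that one of these paths lies in $T_\varepsilon(D)$.

If not, choose $s_\alpha$ with $\operatorname{def}(\mathbf c_{\alpha,s_\alpha})\ge\varepsilon$ for every $\alpha$. Let $D_\infty$ be the algebra of bounded nets in $D$ modulo null nets. The element $v=(v_{\alpha,s_\alpha})_\alpha$ of $D_\infty$ commutes with $D$ and annihilates $I$. Thus $f\otimes x\mapsto f(v)x$ defines a \*-homomorphism $\Phi:C([0,1],D)\to D_\infty$ that vanishes on $C_0((0,1],I)$. It follows that
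$$\|\Phi(z)\|\le\max\Big(\|z(0)\|,\ \max_t\|\kappa(z(t))\|\Big)\qquad(z\in C([0,1],D)).$$
The map $\Phi$ sends the tuple $\mathbf z(t)=(1-t)\mathbf c+t\mathbf y$ to $(\mathbf c_{\alpha,s_\alpha})_\alpha$. Taking $z=h(\mathbf z)$ gives $\limsup_\alpha\operatorname{def}(\mathbf c_{\alpha,s_\alpha})<\varepsilon$, a contradiction. ∎

The next lemma is the only place where chain nuclearity is used.

**Lemma 2 (absorption up to homotopy).** *Let $\theta$ be a representation of $A$ over a unital C\*-algebra $D$, and let $\varepsilon>0$. There are a representation $\theta'$ over $D$ and a unitary $U$ onto $H_D$ such that $U(\theta\oplus\theta')U^*\sim_\varepsilon\sigma_D$ in $\mathcal L(H_D)$.*

*Proof.* Choose $\eta>0$ so that every tuple within distance $4\eta$ of a \*-homomorphism has defect less than $\varepsilon$. Take $S=\{a_1,\dots,a_K\}$ with $2^{-K}\le\eta$, and write $\prec$ for $\prec_{S,\eta}$. An isometry $V$ witnessing $\rho\prec\rho'$ then satisfies
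$$\sup_k2^{-k}\|V\rho(a_k)-\rho'(a_k)V\|\le\eta .$$

*Step 1: there is a chain $\theta=\theta_0\prec\theta_1\prec\dots\prec\theta_m=\sigma_D$.* Let $\mathcal E$ be the module of $\theta$. Take a chain from the definition of chain nuclearity and apply the interior tensor product $-\otimes_\theta\mathcal E$. This gives a chain from $\theta|_{\theta(1)\mathcal E}$ to the representation $\pi\otimes1$ on $H_\pi\otimes\theta(1)\mathcal E$. Add the zero representation on $(1-\theta(1))\mathcal E$ to every term. The first term is now $\theta$. By stabilization, the last term is a direct summand of $((\pi\oplus0)^\infty)_D$. Now (1) completes the chain.

*Step 2: if $\rho\prec\rho'$, then a unitary conjugate of $\rho^\infty\oplus\rho'^\infty$ is within $4\eta$ of $\rho'^\infty$.* Let $\mathbf r$ be the compression of the tuple $\rho'$ to the range of $1-VV^*$. The diagonal and off-diagonal errors each contribute at most $\eta$, so $\rho'$ is within $2\eta$ of $V\rho V^*\oplus\mathbf r$. Up to unitary equivalence, therefore,
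$$\rho'^\infty\ \approx_{2\eta}\ \rho^\infty\oplus\mathbf r^\infty\ \cong\ \rho^\infty\oplus\rho^\infty\oplus\mathbf r^\infty\ \approx_{2\eta}\ \rho^\infty\oplus\rho'^\infty .$$

*Step 3.* Put $\Sigma_i=\theta_i^\infty\oplus\dots\oplus\theta_m^\infty$. By Step 2, a unitary conjugate of $\Sigma_{i-1}$ is within $4\eta$ of $\Sigma_i$. Starting from $\Sigma_m\cong\sigma_D$, we can therefore realize all the $\Sigma_i$ on $H_D$ with consecutive distances at most $4\eta$. Each $\Sigma_i$ has defect zero, so the segments joining consecutive terms lie in $T_\varepsilon$. Finally, $\theta$ is a direct summand of $\Sigma_0$. ∎

The third lemma returns from infinite dimensions to matrices. The idea is that a perturbation with entries in $J$ involves only $o(d_n)$ copies of $\sigma$. Any finite portion of those copies can be found inside the original matrices.

Fix a tuple $\mathbf q\in T(B)$ lifting $e$.

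**Lemma 3 (return to matrices).** *Let $L=\mathbb C\oplus H$ and $\mathbf y\in T(\mathcal L(L_B))$. Suppose every term of $\mathbf y-(\mathbf q\oplus\sigma_B)$ lies in $\mathcal K(L)\otimes J$. Then $e$ has a lift $\mathbf b\in T(B)$ with $\operatorname{def}(\mathbf b)\le\operatorname{def}(\mathbf y)$.*

*Proof.* Let $C\subset B$ be the separable C\*-algebra generated by $1$, the $q_k$, and all matrix entries of the terms of $\mathbf y-(\mathbf q\oplus\sigma_B)$. Put $J_0=C\cap J$. Then $C/J_0=A_1$, and those terms lie in $\mathcal K(L)\otimes J_0$.

*Step 1: there is a projection $p\in J$ with $pj=j=jp$ for all $j\in J_0$.* Represent a strictly positive element of $J_0$ by positive matrices $j_n$. Put $t_n=\|j_n\|_2^{1/2}+1/n$ and $p_n=1_{[t_n,\infty)}(j_n)$. Then $\operatorname{tr}(p_n)\le\|j_n\|_2$ and $\|(1-p_n)j_n\|\le t_n$. Both tend to zero along $\omega$, so $p=(p_n)$ works.

*Step 2: there are $w_1,w_2,\ldots\in B$ with*
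$$w_i^*cw_l=\delta_{il}\operatorname{tr}(c)\,p\qquad(c\in C).\tag{2}$$
Let $c_1=1,c_2,\dots$ be dense in the self-adjoint unit ball of $C$. Represent them by self-adjoint contractions $c_{k,n}$, with $c_{1,n}=1$. Let $r_n=\operatorname{rank}p_n$, and put
$$m_n=\big\lfloor(d_n/(r_n+1))^{1/4}\big\rfloor,\qquad \gamma_n=m_n^2(r_n+1)/d_n .$$
Along $\omega$ we have $m_n\to\infty$ and $\gamma_n\to0$. So we need only consider $n$ with $m_n\ge1$ and $\gamma_n\le1/2$.

We choose $m_nr_n$ unit vectors in $\mathbb C^{d_n}$ one at a time. At each stage let $W$ be the orthogonal complement of the vectors $c_{k,n}\zeta'$, where $k\le m_n$ and $\zeta'$ has already been chosen. Its codimension is at most $\gamma_nd_n$.

For $\zeta$ uniform on the unit sphere of $W$, the mean of $\langle\zeta,c_{k,n}\zeta\rangle$ is the normalized trace of the compression of $c_{k,n}$ to $W$. This is within $2\gamma_n$ of $\operatorname{tr}(c_{k,n})$. The variance is at most $1/\dim W\le2/d_n$. Summing the variances over $k\le m_n$, we find a unit vector $\zeta\in W$ with
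$$|\langle\zeta,c_{k,n}\zeta\rangle-\operatorname{tr}(c_{k,n})|\le2\gamma_n+\sqrt{2\gamma_n}\qquad(k\le m_n).$$
Take it as the next vector.

The chosen vectors are orthonormal. For $k\le m_n$, the compression of $c_{k,n}$ to their span is diagonal, with entries satisfying the estimate above. Divide the vectors into $m_n$ sets of size $r_n$. Let $w_{i,n}$ be a partial isometry from the range of $p_n$ onto the span of the $i$-th set, and put $w_{i,n}=0$ for $i>m_n$. Then $w_i=(w_{i,n})_n$ satisfies (2).

*Step 3: a homomorphism back to $B$.* By (2), the assignment $\bar c\otimes\delta_i\mapsto cw_i$ extends to a bounded linear map $H\to B$, written $\xi\mapsto w_\xi$. It satisfies
$$w_\xi^*w_\zeta=\langle\xi,\zeta\rangle p,\qquad cw_\xi=w_{\sigma_1(\bar c)\xi}\qquad(\xi,\zeta\in H,\ c\in C).\tag{3}$$
In particular $J_0w_\xi=0$ for $\xi\in H$. Extend the map linearly to $L$ by setting $w_{\xi_0}=1$, where $\xi_0=1\oplus0$. Then
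$$j\,w_\xi^*w_\zeta\,j'=\langle\xi,\zeta\rangle jj'\qquad(\xi,\zeta\in L,\ j,j'\in J_0).$$
Write $\xi\zeta^*$ for the rank-one operator. The last identity shows that
$$\Lambda_0(\xi\zeta^*\otimes j)=w_\xi\,j\,w_\zeta^*$$
defines a \*-homomorphism $\Lambda_0:\mathcal K(L)\otimes J_0\to J$.

For $c\in C$ put $\iota(c)=c\oplus(\sigma_1(\bar c)\otimes1)\in\mathcal L(L_B)$. These operators multiply $\mathcal K(L)\otimes J_0$ into itself, so
$$E=\iota(C)+\mathcal K(L)\otimes J_0$$
is a C\*-algebra. We have $\Lambda_0(\iota(c)z)=c\Lambda_0(z)$ for $z\in\mathcal K(L)\otimes J_0$. Indeed, for $z=\xi\zeta^*\otimes j$ this is immediate when $\xi=\xi_0$, and follows from (3) when $\xi\in H$.

If $\iota(c)\in\mathcal K(L)\otimes J_0$, then its corner entry $c$ lies in $J_0$. In that case $\iota(c)=\xi_0\xi_0^*\otimes c$, so $\Lambda_0(\iota(c))=c$. Consequently
$$\Lambda(\iota(c)+z)=c+\Lambda_0(z)$$
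is a well-defined \*-homomorphism $E\to B$.

The tuple $\mathbf y$ lies in $E$. Its image $\mathbf b=\Lambda(\mathbf y)$ equals $\mathbf q$ modulo $J$, and $\operatorname{def}(\mathbf b)\le\operatorname{def}(\mathbf y)$. ∎

**Lemma 4 (lifting the KK-class).** *The class $[e]\in KK(A,M)$ lies in the image of $KK(A,B)$.*

*Proof.* We have $K_0(M)=\mathbb R$ and $K_1(M)=0$. These groups are divisible, so (UCT) gives $KK(A,M)=\operatorname{Hom}(K_0(A),\mathbb R)$. Also by (UCT), every homomorphism $K_0(A)\to K_0(B)$ comes from $KK(A,B)$. It therefore suffices to split $K_0(B)\to\mathbb R$ over the countable group $\Gamma=e_*K_0(A)=\{t_1,t_2,\dots\}$.

Let $Z$ be the group of integer sequences $(r_n)$ with $\lim_\omega|r_n|/d_n<\infty$, modulo equality $\omega$-almost everywhere. Send a nonnegative sequence to the class of a sequence of projections of ranks $r_n$ in a fixed matrix amplification of $B$. This extends to a homomorphism $Z\to K_0(B)$. Its composite with $K_0(B)\to\mathbb R$ is $(r_n)\mapsto\lim_\omega r_n/d_n$.

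Each group $\Gamma_k=\langle t_1,\dots,t_k\rangle$ is free abelian. Send each element $t$ of a basis to $\lfloor td_n\rfloor$. This defines homomorphisms $r_{k,n}:\Gamma_k\to\mathbb Z$ with $|r_{k,n}(t_i)-t_id_n|\le C_k$ for $i\le k$, where $C_k$ is independent of $n$. Choose $k(n)\to\infty$ so slowly that $C_{k(n)}/d_n\to0$. For each $t\in\Gamma$, the integer $r_{k(n),n}(t)$ is defined for all large $n$. The homomorphism $t\mapsto(r_{k(n),n}(t))_n$ gives the required splitting. ∎

## 4. Proof of Theorem C

Fix $\varepsilon>0$. We first construct a lift of $e$ with defect less than $\varepsilon$.

By Lemma 4 there is a Cuntz pair $\psi_+,\psi_-:A\to\mathcal L(H_B)$ with $[\bar\psi_+,\bar\psi_-]=[e]$. The Cuntz pair $(0\oplus\bar\psi_+,\ e\oplus\bar\psi_-)$ on $M\oplus H_M$ then has class zero. Put $L=\mathbb C\oplus H\oplus H$. By (DE), there are a representation $\theta$ on $H_M$ and unitaries $u_n\in1+\mathcal K(L)\otimes M$ such that
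$$u_n(0\oplus\bar\psi_+\oplus\theta)u_n^*\longrightarrow e\oplus\bar\psi_-\oplus\theta .\tag{4}$$

We may add a common summand to $\psi_+$ and $\psi_-$ and conjugate both by one unitary. We may likewise enlarge and conjugate $\theta$. Relation (4) persists if we extend each $u_n$ by the identity and conjugate it accordingly. By Lemma 2, we may therefore assume that
$$\psi_-\sim_\varepsilon\sigma_B,\qquad\theta\sim_\varepsilon\sigma_M .$$
Apply Lemma 1 to $\mathcal L(H_B)\to\mathcal L(H_M)$, starting at $\sigma_B$. It gives a tuple $\mathbf t\sim_\varepsilon\sigma_B$ with $\bar{\mathbf t}=\theta$.

The unitary group of each $M_k(M)$ is connected. Hence the group of unitaries in $1+\mathcal K(L)\otimes M$ is connected, and each $u_n$ lifts to a unitary $\tilde u_n\in1+\mathcal K(L)\otimes B$. Define tuples in $D=\mathcal L(L_B)$ by
$$\mathbf y_n=\tilde u_n(0\oplus\psi_+\oplus\mathbf t)\tilde u_n^*,\qquad\mathbf z=\mathbf q\oplus\psi_-\oplus\mathbf t .$$
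Then $\operatorname{def}(\mathbf y_n)=\operatorname{def}(\mathbf t)<\varepsilon$.

Let $\kappa$ be the quotient map of $D$ by the ideal $\mathcal K(L)\otimes J$. The terms of $\mathbf y_n-\mathbf z$ lie in $\mathcal K(L)\otimes B$. By (4), their images in $\mathcal K(L)\otimes M$ tend to zero. Thus $\kappa(\mathbf y_n)\to\kappa(\mathbf z)$.

Since $h(\mathbf q)\in J$, every tuple $\mathbf s$ on $H_B\oplus H_B$ satisfies $\operatorname{def}\kappa(\mathbf q\oplus\mathbf s)\le\operatorname{def}(\mathbf s)$. The paths from $\psi_-$ and $\mathbf t$ to $\sigma_B$ therefore show that
$$\kappa(\mathbf z)\sim_\varepsilon\kappa(\mathbf q\oplus\sigma_B\oplus\sigma_B).$$
Path components are open, so the same relation holds with $\mathbf y_n$ in place of $\mathbf z$ once $n$ is large.

Now apply Lemma 1 to $\kappa$, starting at such a $\mathbf y_n$. We obtain $\mathbf y\in T_\varepsilon(D)$ that equals $\mathbf q\oplus\sigma_B\oplus\sigma_B$ modulo $\mathcal K(L)\otimes J$. Since $\sigma\oplus\sigma\cong\sigma$, Lemma 3 gives a lift of $e$ in $T_\varepsilon(B)$.

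**Passing to defect zero.** For each $m$ choose a lift $\mathbf b^m\in T_{1/m}(B)$ of $e$. Represent $\mathbf b^m$ and $\mathbf q$ by tuples $\mathbf b^m_n$ and $\mathbf q_n$ in $M_{d_n}$. The set
$$X_m=\{n\ge m:\ \operatorname{def}(\mathbf b^m_n)<1/m,\ \ \|b^m_{n,k}-q_{n,k}\|_2<1/m\text{ for all }k\le m\}$$
belongs to $\omega$. Let $m(n)$ be the largest $m$ with $n\in X_m$, or $1$ if there is none. Then $m(n)\to\infty$ along $\omega$. The tuple $(\mathbf b_n^{m(n)})_n$ has defect zero and lifts $e$. This proves the first assertion.

**Traces.** Let $\tau=\operatorname{tr}\circ e_0$ be a faithful hyperlinear trace. Then $e_0$ is injective. Apply the first assertion, with dimensions $2d_n$, to $e_0\oplus0:A\to M_2(M)$, and let $\tilde e$ be a lift. The projection $\tilde e(1)$ has normalized trace $1/2$ and is represented by projections $P_n$. Its corner is $\prod_\omega M_{\operatorname{rank}P_n}$. As a map into this corner, $\tilde e$ is unital and induces $\tau$. ∎

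## 5. Chain amenable groups

### Proof of Theorem B

MF groups are clearly hyperlinear. For the converse, by Theorem C it suffices to show that $A=C_r^*(G)$ is chain nuclear.

Let $\pi$ be a unitary representation of $G$. By Fell absorption, $g\mapsto\pi(g)\otimes\lambda(g)$ extends to a representation $\hat\pi$ of $A$ on $H_\pi\otimes A$. The trivial representation gives $\mathrm{id}_A$. The unitary $\delta_g\otimes a\mapsto\delta_g\otimes\lambda(g)a$ conjugates $\lambda_A$ to $\hat\lambda$.

If $V$ witnesses $\pi\prec_{S,\eta}\pi'$, then $V\otimes1$ witnesses $\hat\pi\prec_{\lambda(S),\eta}\hat\pi'$. The group ring is dense in $A$ and all representations are contractive. So for any finite subset of $A$ and any tolerance, a chain for sufficiently large $S$ and small $\eta$ gives the required chain over $A$. ∎

### Two criteria

Call a unitary representation *tempered* if it is weakly contained in $\lambda$. By (V), every tempered $\pi$ satisfies $\pi\prec_{S,\eta}\lambda^\infty$. To prove chain amenability, it is therefore enough to find chains from $1_G$ to tempered representations.

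The first criterion uses a tensor-product analogue of the Julg–Valette deformation for trees [JV].

**Proposition 5.** *Suppose $G$ acts on a CAT(0) cube complex, and every subgroup with a bounded orbit in the edge-path metric is amenable. Then $G$ is chain amenable.*

*Proof.* Fix a vertex $o$. Let $X$ be the countable $G$-set of half-spaces that separate two points of $Go$, and let $P\subset X$ consist of those containing $o$. Then $|gP\triangle P|=2d(o,go)$.

Let $\beta_0$ be the permutation representation on the Hilbert space with orthonormal basis $\delta_E$, where $E$ ranges over the finite subsets of $X$. It contains $1_G$, spanned by $\delta_\varnothing$. The operators $Z_x\delta_E=\delta_{E\triangle\{x\}}$ are commuting self-adjoint unitaries. Define
$$c(g)=\sum_{x\in X}\big(1_{gP}(x)-1_P(x)\big)Z_x,\qquad\beta_t(g)=e^{itc(g)}\beta_0(g).$$
The sum is finite, and $c(gg')=c(g)+\beta_0(g)c(g')\beta_0(g)^*$. Thus each $\beta_t$ is a unitary representation, and
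$$\|\beta_t(g)-\beta_s(g)\|\le|t-s|\,|gP\triangle P| .$$
Subdividing $[0,\pi/2]$ gives a chain from $1_G$ to $\beta_{\pi/2}$ for any $(S,\eta)$.

Since $e^{\pm i\pi Z_x/2}=\pm iZ_x$, the operator $\beta_{\pi/2}(g)$ maps the line $\mathbb C\delta_E$ to the line $\mathbb C\delta_{gE\triangle gP\triangle P}$. Hence $\beta_{\pi/2}$ is a direct sum of representations induced from characters of the stabilizers of these lines. If $g$ stabilizes $\mathbb C\delta_E$, then $|gP\triangle P|=|gE\triangle E|\le2|E|$. Each stabilizer therefore has a bounded orbit and is amenable. It follows that $\beta_{\pi/2}$ is tempered. ∎

Say that a countable group $N$ has *property (P)* if there are normalized positive definite functions $\varphi_i\to1$ pointwise, with each $\varphi_i$ in $\ell^{p_i}(N)$ for some $p_i<\infty$. Finitely generated free groups have (P), by Haagerup's positive definite functions $e^{-t|g|}$.

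**Proposition 6.** *Let $N$ be a normal subgroup of $G$ with property (P). If $Q=G/N$ is exact and chain amenable, then $G$ is chain amenable. In particular, (P) implies chain amenability.*

*Proof.* Fix a finite $S\subset G$ and $\eta>0$. Pulling back a chain for $Q$ gives a chain from $1_G$ to $\lambda_Q^\infty$. Chains can be amplified, so it remains to connect $\lambda_Q$ to a tempered representation of $G$.

Since $Q$ is exact, there are a finite $R\subset Q$ and unit vectors $\zeta_x\in\ell^2(Q)$, all supported in $R$, such that
$$\|\lambda_Q(s)\zeta_x-\zeta_{sx}\|\le\eta/2\qquad(s\in S,\ x\in Q);$$
see [BO, §5.1]. Choose a section $r:Q\to G$, and put $n(g,x)=r(gx)^{-1}g\,r(x)\in N$.

By (P), there is a representation $\pi$ of $N$ with a cyclic unit vector $v$ whose coefficient lies in $\ell^p(N)$ for some $p<\infty$, and with
$$\|\pi(n(s,x))v-v\|\le\eta/2\qquad(s\in S,\ x\in R).$$
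Realize $\Pi=\operatorname{Ind}_N^G\pi$ on $\ell^2(Q)\otimes H_\pi$ by $\Pi(g)(\delta_x\otimes\xi)=\delta_{gx}\otimes\pi(n(g,x))\xi$. Then
$$\|\Pi(s)(\zeta_x\otimes v)-\zeta_{sx}\otimes v\|\le\eta\qquad(s\in S,\ x\in Q).$$
The isometry $\delta_x\mapsto\delta_x\otimes(\zeta_x\otimes v)$ witnesses $\lambda_Q\prec_{S,\eta}\lambda_Q\otimes\Pi$, because the errors for distinct $x$ are orthogonal. Tensoring with $\Pi^{\otimes k}$ gives
$$\lambda_Q\otimes\Pi^{\otimes k}\prec_{S,\eta}\lambda_Q\otimes\Pi^{\otimes(k+1)}\qquad(k\ge0).$$

The vectors $\delta_x\otimes\pi(n)v$, for $x\in Q$ and $n\in N$, are total, and their coefficients for $\Pi|_N$ lie in $\ell^p(N)$. Take $m\ge p/2$. By Hölder's inequality, $(\Pi|_N)^{\otimes m}$ has a total set of vectors with $\ell^2$ coefficients, so it is tempered. Therefore
$$\lambda_Q\otimes\Pi^{\otimes m}\cong\operatorname{Ind}_N^G\big((\Pi|_N)^{\otimes m}\big)$$
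is tempered. ∎

## 6. Proof of Theorem A

In each case we check chain amenability, the UCT and hyperlinearity, and then apply Theorem B.

**Part 1.** Each factor of the ambient group acts properly and isometrically on a real hyperbolic space, a complex hyperbolic space, or a locally finite regular tree. Choose base points $o_i$ and put $\ell(g)=\sum_id(o_i,g_io_i)$. These metrics are conditionally of negative type ([FH]; [BHV, Chapter 2]). So $e^{-t\ell}$ is positive definite for every $t>0$.

The Haar measure of $\{\ell\le R\}$ grows at most exponentially in $R$. Since $G$ is discrete, some compact neighborhood of the identity has pairwise disjoint left $G$-translates. Comparing volumes gives
$$|\{g\in G:\ell(g)\le R\}|\le Ce^{cR}$$
for some constants $C,c$. Thus $e^{-t\ell}\in\ell^p(G)$ whenever $p>c/t$.

So $G$ has (P), and in particular the Haagerup property. Proposition 6 and (Tu) apply. Every finitely generated subgroup of $G$ embeds in a finite product of finitely generated linear groups, and so is residually finite by Mal'cev's theorem. Hence $G$ is hyperlinear.

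**Part 2.** Subgroups with bounded orbits are finite, so Proposition 5 applies. In the notation of its proof, $g\mapsto1_{gP}-1_P$ is a proper cocycle into $\ell^2(X)$. Thus $G$ has the Haagerup property, and (Tu) applies. Hyperlinearity is assumed.

**Part 3.** A subgroup with a bounded orbit in the Bass–Serre tree fixes a vertex, and so is amenable. Proposition 5 applies. The UCT follows from (Tu) for the vertex and edge groups, together with (Pi). The fundamental group of a graph of sofic groups with amenable edge groups is sofic [CHR], so $G$ is hyperlinear.

**Part 4.** We show by induction on $m$ that $H$ is exact, chain amenable and residually finite, and that $C_r^*(H)$ satisfies the UCT. The case $m=0$ is trivial. For $m\geq1$, both $H/N_1$ and $N_{m-1}$ have shorter series of the same kind.

Exactness passes to extensions [BO, §5.1], so $H$ is exact. Proposition 6 with $N=N_1$ shows that $H$ is chain amenable.

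The quotient $F=H/N_{m-1}$ is free, so $H=N_{m-1}\rtimes F$. A semidirect product of finitely generated residually finite groups is residually finite (Mal'cev), so $H$ is residually finite. The group $H$ acts on the Cayley tree of $F$ with finite quotient and with all stabilizers equal to $N_{m-1}$. Thus (Pi) gives the UCT.

Hence $H$ is MF. If $H$ has index $k$ in $G$, there is a unital trace-preserving embedding $C_r^*(G)\subset M_k(C_r^*(H))$. So $G$ is MF. ∎

For the braid group on $n$ strands, take $H$ to be the pure braid group $P_n$. The kernels of the strand-forgetting maps $P_n\to P_k$ form the required series.

## 7. Limits of the result

Our matrix models are asymptotically multiplicative in operator norm. Except for free groups, we do not claim that they can be made into genuine representations, as they are in [LM], [MT] and parts of [GKMP] and [GKM]. In particular, [GKM] asks for strongly convergent representations with finite image for free-by-cyclic groups, free-by-free groups and $P_4$. Theorem A answers only the MF form of those questions.

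An infinite Kazhdan group is not chain amenable. If $(S,\eta)$ is chosen with $S$ a Kazhdan set and $\eta$ below the Kazhdan constant, then nonzero invariant vectors persist along every chain. So the method says nothing about $SL_3(\mathbb Z)$ or about lattices in $Sp(n,1)$ for $n\ge2$.

I do not know whether every group with the Haagerup property is chain amenable. If so, Theorem B would show that every hyperlinear group with the Haagerup property is MF.
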